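\documentclass{amsart}

\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\di{\,{\rm d}}
\newcommand\dm{\,{\rm d}\mu}
\newcommand\nep{{\rm e}}
\newcommand\EE{\mathcal E}
\newcommand\GG{\mathcal G}
\newcommand\MM{\mathcal M}
\newcommand\ep{\varepsilon}

\begin{document}

\title[Heat kernels with measurable coefficients]
{Heat kernels with measurable coefficients\\ on Lie groups of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected Lie group with a right Haar measure and a basis $X_1,\dots,X_n$ of left-invariant vector fields. We say that Aronson's theorem holds on $G$ if the heat kernel of every uniformly elliptic operator $-\sum X_ia_{ij}X_j$ with measurable coefficients is comparable, for all times, to that of the Laplacian. We show that this happens if and only if $G$ has polynomial growth or is amenable and Gromov hyperbolic. In particular, it happens on the $ax+b$ groups, which have exponential growth. The proof rests on a two-sided heat kernel estimate on Gromov hyperbolic manifolds, which we show to be equivalent to a volume condition. As a consequence, the endpoint theory of the heat maximal function extends to measurable coefficients.
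\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $G$ be a connected Lie group with a right Haar measure $\rho$. Fix a basis $X_1,\dots,X_n$ of left-invariant vector fields, and give $G$ the Riemannian metric for which it is orthonormal. By a \emph{coefficient matrix} we mean a measurable field $A=(a_{ij})$ of real symmetric matrices such that $\Lambda^{-1}I\le A\le\Lambda I$ for some constant $\Lambda$. The operator
$$
L_A=-\sum_{i,j}X_i\,a_{ij}\,X_j
$$
is defined on $L^2(\rho)$ by its quadratic form, and $p^A_t(x,y)$ denotes the kernel of $\nep^{-tL_A}$ with respect to $\rho$.

When $G=\RR^2\rtimes\RR^+$ and $A=I$, this kernel is given by an explicit formula. P.~Sj\"ogren and M.~Vallarino \cite{SV} used the formula to prove that the heat maximal operator maps the atomic Hardy space into $L^1$ without characterizing it. In $\RR^n$ such results do not depend on any formula, because of the theorems of J.~Nash \cite{N} and D.G.~Aronson \cite{Ar}. We ask on which groups the heat kernel is determined by the geometry in the same way.

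\begin{definition}
The group $G$ has the \emph{Aronson property} if for every coefficient matrix $A$ there are positive constants $c_1,\dots,c_4$ such that
\begin{equation}\label{aronson}
c_1\,p^I_{c_2t}(x,y)\le p^A_t(x,y)\le c_3\,p^I_{c_4t}(x,y)\qquad\forall t>0,\quad\forall x,y\in G\,.
\end{equation}
\end{definition}

Our main result describes these groups completely.

\begin{theorem}\label{groups}
A connected Lie group has the Aronson property if and only if it has polynomial growth or is amenable and Gromov hyperbolic.
\end{theorem}

The second class contains the $ax+b$ groups, the Damek--Ricci spaces and all groups with a left-invariant metric of negative curvature. For these groups, \eqref{aronson} comes from an estimate in which no group is involved, and whose setting is the following.

Let $M$ be a connected, complete Riemannian or sub-Riemannian manifold with distance $d$, and let $\mu$ be a measure whose density is locally bounded above and below. We make three standing assumptions.
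\begin{itemize}
\item[(H1)] For each $r_0$, the doubling inequality $\mu(2B)\le C\mu(B)$ and the Poincar\'e inequality $\int_B|u-u_B|^2\dm\le Cr^2\int_B|\nabla u|^2\dm$ hold for all balls $B$ of radius $r\le r_0$, with $C=C(r_0)$.
\item[(H2)] $M$ is Gromov hyperbolic: for some $\delta$, the products $(x|y)_z=\frac12\big(d(x,z)+d(y,z)-d(x,y)\big)$ satisfy
\begin{equation}\label{hyp}
(x|y)_z\ge\min\big((x|v)_z,(v|y)_z\big)-\delta\,.
\end{equation}
\item[(H3)] Every point $z$ is the origin of four geodesic rays such that $(x|y)_z\le\delta$ whenever $x$ and $y$ lie on different rays.
\end{itemize}
Conditions (H2) and (H3) hold on every simply connected complete manifold of dimension at least $2$ and curvature at most $-1$.

Fix a geodesic ray $\gamma$ with endpoint $\xi$ at infinity, and set
$$
h(x)=\lim_{s\to\infty}\big(s-d(x,\gamma(s))\big)\,,\qquad \kappa(x,y)=\tfrac12\big(d(x,y)+h(y)-h(x)\big)\,.
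$$
From each point $x$ there issues a \emph{vertical} geodesic ray $s\mapsto x^s$, that is, one with $h(x^s)=h(x)+s$. The point $x\wedge y=x^{\kappa(x,y)}$ is, up to a bounded error, where the vertical rays from $x$ and $y$ merge. We write $m(x)=\mu(B(x,1))$.

\begin{definition}
We call $\mu$ a \emph{coarse flow measure} if, for some $a\ge\delta+3$, the \emph{tents} $T(x)=\{y:\kappa(x,y)<a\}$ satisfy
\begin{equation}\label{flow}
\mu\big(T(x)\cap B(x,r)\big)\sim r\,m(x)\qquad\forall x\in M,\quad\forall r\ge1\,.
\end{equation}
\end{definition}

The basic example is the $ax+b$ group with coordinates $(b,s)\in\RR^n\times\RR$, vector fields $\partial_s$, $\nep^s\partial_{b_i}$ and right Haar measure $\di b\di s$. There $h=s$, the tents are essentially Carleson boxes, and $m(x\wedge x')\sim(\nep^s+\nep^{s'}+|b-b'|)^n$.

Given a coefficient matrix $A$ on $M$, let $L$ be the operator on $L^2(\mu)$ defined by the form $\EE(u,v)=\int A\nabla u\cdot\nabla v\dm$, and let $p_t$ be its heat kernel. The symbol $\asymp$ stands for an upper and a lower bound of the indicated form, with different positive constants in front and in the exponent.

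\begin{theorem}\label{main}
\begin{itemize}
\item[(i)] If $\mu$ is a coarse flow measure, then for every $A$
\begin{equation}\label{twosided}
p_t(x,y)\asymp\frac{1+d(x,y)}{t^{3/2}\,m(x\wedge y)}\,\nep^{-c\,d(x,y)^2/t}\qquad\forall t\ge1,\quad\forall x,y\in M\,.
\end{equation}
\item[(ii)] In that case there is $\alpha\in(0,1)$ such that, for $t\ge1$ and $d(x,x')\le1$,
$$
|p_t(x,y)-p_t(x',y)|\le C\,d(x,x')^{\alpha}\,\frac{1+d(x,y)\,\nep^{-\alpha\kappa(x,y)}}{t^{3/2}\,m(x\wedge y)}\,\nep^{-c\,d(x,y)^2/t}\,.
$$
\item[(iii)] Conversely, if \eqref{twosided} holds for one $A$, then $\mu$ is a coarse flow measure.
\end{itemize}
The constants in {\rm(i)} and {\rm(ii)} depend on $A$ only through $\Lambda$.
\end{theorem}

\begin{remark}
Part (ii) implies that $\|p_t(x,\cdot)-p_t(x',\cdot)\|_1\le C\,d(x,x')/\sqrt t$ when $d(x,x')\ge1$; see Section \ref{maxsec}. At large scales one thus gets a Lipschitz estimate, although the coefficients are only measurable.
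\end{remark}

We apply this to the heat maximal operator $\MM f=\sup_{t>0}|\nep^{-tL}f|$. Fix $C_0$ and a family of sets $R$ of positive measure with the following property: for some $r=r(R)$, the diameter of $R$ is at most $C_0r$ and the set $R^*=\{x:d(x,R)<r\}$ satisfies $\mu(R^*)\le C_0\mu(R)$. An atom is a function of mean zero which is supported in such a set and bounded by $\mu(R)^{-1}$, and $H^1$ is the corresponding atomic space. On $\RR^2\rtimes\RR^+$ we take the Calder\'on--Zygmund sets of W.~Hebisch and T.~Steger \cite{HS}, so that $H^1$ is the space of \cite{V,SV}.

\begin{theorem}\label{maximal}
Let $\mu$ be a coarse flow measure and $A$ any coefficient matrix.
\begin{itemize}
\item[(i)] The operator $\MM$ is of weak type $(1,1)$ and bounded from $H^1$ to $L^1$.
\item[(ii)] On $\RR^2\rtimes\RR^+$, the inequality $\|f\|_{H^1}\le C\|\MM f\|_1$ fails.
\end{itemize}
\end{theorem}

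For $A=I$ on $\RR^2\rtimes\RR^+$, the weak type estimate is due to M.~Cowling, G.~Gaudry, S.~Giulini and G.~Mauceri \cite{CGGM}, and the rest is the theorem of \cite{SV}. We now describe earlier work related to the other two theorems.

On groups of polynomial growth, the Aronson property was proved by L.~Saloff-Coste and D.W.~Stroock \cite{SS}. A.~Grigor'yan \cite{Gr} and Saloff-Coste \cite{SC} then showed that two-sided Gaussian bounds on a manifold are equivalent to doubling and the Poincar\'e inequality at all scales. Theorem \ref{main} is an equivalence of this kind in a setting where doubling, and with it the parabolic Harnack inequality, fails at large scales. On general Lie groups, the bounds of O.~Bratteli and D.W.~Robinson \cite{BR} for variable coefficients contain factors $\nep^{\pm\omega t}$. On some discrete amenable groups of exponential growth, I.~Benjamini and D.~Revelle \cite{BeR} found that even the Green function is unstable.

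For the Laplacian of a hyperbolic or Damek--Ricci space, \eqref{twosided} follows from the sharper estimates of E.B.~Davies and N.~Mandouvalos \cite{DM} and of J.-Ph.~Anker, E.~Damek and C.~Yacoub \cite{ADY}, which use spherical analysis. The decay of invariant heat kernels on general groups was studied by N.Th.~Varopoulos \cite{Va}. Integrated estimates for heat kernels and their gradients were obtained for distinguished Laplacians in \cite{HS,MOV,LM}. A.~Martini, F.~Santagati, A.~Tabacco and Vallarino \cite{MSTV} proved them on trees with flow measures, and asked whether the continuous theory survives under less rigid assumptions on the operator and the manifold. Theorem \ref{main} gives a positive answer as regards the size and regularity of the heat kernel.

Our treatment of the Green function builds on the inequality of A.~Ancona \cite{An}. S.~Gou\"ezel and S.P.~Lalley \cite{GL,Go} extended that inequality to the bottom of the spectrum for hyperbolic groups, and F.~Ledrappier and S.~Lim \cite{LL} did so for universal covers of compact negatively curved manifolds. They deduced $t^{-3/2}$ asymptotics for fixed $x$ and $y$. From these papers we take the iteration in Proposition \ref{ancona} and the idea of a differential inequality in the spectral parameter. Their use of a group action is replaced here by a Hardy inequality and the method of S.~Agmon \cite{Ag}. To pass from the resolvent to the heat kernel, we show that the semigroup is analytic on a suitable weighted space of bounded functions.

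\bigskip

The letters $c$ and $C$ denote positive constants whose value may change at each occurrence. We write $f\lesssim g$ for $f\le Cg$, and $f\sim g$ when also $g\lesssim f$.

\section{The geometry of flow measures}\label{geom}

We put
$$
\ell(x,y)=1+d(x,y)\,,\qquad\Gamma(x,y)=1/m(x\wedge y)\,,
$$
and write simply $d$, $\ell$, $\Gamma$ when the arguments are $x,y$. By (H1), $m(y)\lesssim\nep^{Cd}m(x)$.

Since $\kappa(x,y)=\lim_s(y|\gamma(s))_x$, we also write $\kappa(x,y)=(y|\xi)_x$, and \eqref{hyp} remains valid when one of $x,y,v$ is $\xi$. The function $\kappa$ is nonnegative and $1$-Lipschitz in each variable, $\kappa(x,y)+\kappa(y,x)=d$, and
\begin{equation}\label{cocycle}
\kappa(z',v)=\kappa(z,v)+\kappa(z',z)-(v|z')_z\,.
\end{equation}
Along any vertical ray this gives $\kappa(x^s,y)=\kappa(x,y)-(y|x^s)_x$, which is nonincreasing in $s$. By \eqref{hyp},
\begin{equation}\label{climb}
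\kappa(x,y)-s\le\kappa(x^s,y)\le(\kappa(x,y)-s)_++\delta\,.
\end{equation}
It follows that $(x|y)_{x\wedge y}\le\delta$ and $d(x\wedge y,y\wedge x)\le4\delta$. Hence, up to bounded factors, $\Gamma$ is symmetric and independent of the choice of rays, and we may take it measurable.

By \eqref{climb}, if \eqref{flow} holds for one $a$, it holds for all larger $a$. A quasi-isometry $\pi:M\to M'$ changes Gromov products only by multiplicative and additive constants \cite[Chapter 5]{GH}. Under (H1), the measure of the $1$-neighbourhood of a set is comparable to the sum of $m$ over a net in that set. Therefore (H2), (H3) and \eqref{flow} are preserved by quasi-isometries such that $m\sim m'\circ\pi$.

\begin{lemma}\label{side}
For any $x,y,z$ there is a point $z'$ with $d(z,z')\le C$ such that $(v|x)_z$, $(v|y)_z$ and $\kappa(z,v)$ are at most $3\delta$ for all $v\in T(z')$.
\end{lemma}
\begin{proof}
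Consider the four points at distance $a+5\delta$ from $z$ on the rays of (H3). For each $\omega\in\{x,y,\xi\}$, at most one of them has product with $\omega$ larger than $2\delta$. So one of them, $z'$, satisfies $(z'|\omega)_z\le2\delta$ for all three $\omega$. If $v\in T(z')$, then $(v|z')_z>3\delta$ by \eqref{cocycle}, and \eqref{hyp} gives $(v|\omega)_z\le3\delta$.
\end{proof}

From now on, and until the proof of Theorem \ref{main} (iii), $\mu$ is a coarse flow measure.

\begin{lemma}\label{volume}
There is $\beta>0$ such that
\begin{equation}\label{reverse}
m(x^s)\gtrsim\nep^{\beta s}m(x)\qquad\forall s\ge0\,.
\end{equation}
Moreover, for each $\eta>0$ and all $r\ge1$,
\begin{gather}
\int\Gamma\,\nep^{-d/r}\dm(y)\lesssim r^2\,,\qquad
\int\Gamma\,\nep^{-\eta\kappa(x,y)}\,\nep^{-d/r}\dm(y)\le C_\eta\, r\,,\label{V1}\\
m(x)\int\Gamma^2\,\nep^{-d/r}\dm(y)\lesssim r\,.\label{V2}
\end{gather}
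These integral estimates require only \eqref{reverse} and the upper bound in \eqref{flow}.
\end{lemma}
\begin{proof}
Let $\bar m(x)=\liminf_{r\to\infty}r^{-1}\mu(T(x)\cap B(x,r))$. Then $\bar m\sim m$, and the centre of the ball is irrelevant in this limit. Put $k=a+3\delta$ and $z=x^k$, and take $z'$ from Lemma \ref{side} with $y=x$. For $v\in T(x)$, \eqref{cocycle} gives $(v|x)_z>3\delta$. So $T(x)$ and $T(z')$ are disjoint, and by \eqref{climb} both lie in $T(x^{2k})$. Hence $\bar m(x^{2k})\ge\bar m(x)+\bar m(z')\ge(1+c)\,\bar m(x)$, and \eqref{reverse} follows by iteration.

Suppose next that $j\le\kappa(x,y)<j+1$. Then $y\in T(x^j)$, $\Gamma\sim1/m(x^j)$ and $d\ge j+d(x^j,y)-2\delta$. By \eqref{flow}, the integral of $\Gamma\nep^{-d/r}$ over these $y$ is at most $Cr\nep^{-j/r}$. Summing over $j$, we get \eqref{V1}. Since $m(x)\Gamma\lesssim\nep^{-\beta\kappa(x,y)}$, \eqref{V2} follows.
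\end{proof}

Given $x$ and $y$, let $z_j$, for integers $0\le j\le d$, be the point at distance $j$ from $x$ on a geodesic from $x$ to $y$. We say that $v$ \emph{branches off at} $z_j$ if $(x|v)_{z_j}$ and $(y|v)_{z_j}$ are at most $3\delta+1$. In that case
\begin{equation}\label{branch}
d(x,v)=j+d(z_j,v)+O(1)\,,\qquad d(v,y)=d-j+d(z_j,v)+O(1)\,.
\end{equation}
By \eqref{hyp}, every $v$ branches off at $z_j$ for $j=\lfloor(v|y)_x\rfloor$. By \eqref{branch}, it does so for only boundedly many $j$.

Let $E_j(r)$ be the set of points $v$ which branch off at $z_j$ and satisfy $\kappa(z_j,v)\le3\delta$ and $r\le d(z_j,v)\le K_0r$. Because of Lemma \ref{side} and \eqref{flow}, we can fix $K_0$ so large that for all $r\ge1$
\begin{equation}\label{Ej}
\mu(E_j(r))\gtrsim r\,m(z_j)\,,\qquad\Gamma(z_j,v)\sim1/m(z_j)\quad\forall v\in E_j(r)\,.
\end{equation}

Finally, let $\theta_z$ be the distance obtained by multiplying the length element by
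$$
W_z=\nep^{-\ep d(z,\cdot)}\,.
$$
By \cite[Lemma 4.10]{BHK}, we can fix $\ep=\ep(\delta)\in(0,1)$ such that
\begin{equation}\label{bhk}
\theta_z(x,y)\sim\nep^{-\ep(x|y)_z}\min(1,d(x,y))\qquad\forall x,y,z\in M\,.
\end{equation}
Clearly $|\nabla\theta_z(x,\cdot)|\le W_z$.

\section{The Green function}\label{green}

We first list the consequences of (H1) that we need; see \cite{St} and \cite[Section 2]{HSC}. The kernel $p_t$ is continuous and is the transition density of a conservative diffusion $Z_t$. The parabolic Harnack inequality and H\"older estimate hold on cylinders of bounded size, and
\begin{gather}
p_t(x,y)\asymp\mu(B(x,\sqrt t))^{-1}\,\nep^{-cd^2/t}\qquad{\rm if}~t\le1\,,\label{small}\\
m(x)^{-1}\nep^{-C(t+d^2/t)}\lesssim p_t(x,y)\lesssim\big(m(x)m(y)\big)^{-1/2}\,\nep^{-cd^2/t}\qquad{\rm if}~t\ge1\,.\label{crude}
\end{gather}

For $0\le\lambda\le1$ we define
$$
\GG_\lambda(x,y)=\int_0^\infty\nep^{-\lambda t}p_t(x,y)\di t\,,\qquad
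g_\lambda(x,y)=\int_1^\infty\nep^{-\lambda t}p_t(x,y)\di t\,,
$$
and $U_z=\int_{B(z,1)}\GG_\lambda(\cdot,v)\dm(v)$. The constants in this section do not depend on $\lambda$, so the case $\lambda=0$ always follows by monotone convergence.

By Harnack's inequality, $g_\lambda$ changes by a bounded factor when its arguments move a bounded distance. Together with \eqref{small} and \eqref{crude}, this gives
\begin{equation}\label{basic}
g_\lambda(x,y)\gtrsim\frac{\nep^{-Cd}}{m(x)}\,,\qquad U_z\sim m(z)\,g_\lambda(\cdot,z)\,,\qquad
0\le\GG_\lambda-g_\lambda\lesssim\nep^{-d}g_\lambda\quad{\rm if}~d\ge1\,.
\end{equation}
The function $g_\lambda(\cdot,y)$ is $\lambda$-excessive. We shall use the domination principle: if the $\lambda$-potential of $f\ge0$ is majorized on $\{f>0\}$ by a $\lambda$-excessive function, then it is so everywhere. We also need the identity
\begin{equation}\label{agmon}
\EE(\phi u)=\EE(u,\phi^2u)+\int u^2\,A\nabla\phi\cdot\nabla\phi\dm\,,
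\end{equation}
where $\EE(u)=\EE(u,u)$ and $\phi$ is bounded and Lipschitz.

The operator $L$ has no spectral gap. The following Hardy inequality takes its place.

\begin{lemma}\label{hardy}
For all $z$ and all $u$ in the domain of $\EE$, one has $\int u^2\,W_z\dm\lesssim\EE(u)$.
\end{lemma}
\begin{proof}
We may assume that $u$ has compact support. Let $\bar u(y)$ be its mean over $B(y,1)$. By the Poincar\'e inequality, it is enough to estimate $\int\bar u^2W_z\dm$. The same inequality yields
$$
\bar u(y)^2\lesssim\sum_{k\ge0}(1+k)^2|\bar u(y^k)-\bar u(y^{k+1})|^2
\lesssim\int_{\{v:\,y\in T(v)\}}\frac{\ell(y,v)^2}{m(v)}\,|\nabla u(v)|^2\dm(v)\,.
$$
We claim that for $y\in T(v)$
$$
\frac{\ell(y,v)^2}{m(v)}\,W_z(y)\lesssim\frac{\nep^{-\ep d(y,v)/2}}{m(v)}+\Gamma(z,y)\,\nep^{-\ep d(z,y)/2}\,.
$$
Indeed, $v$ is within bounded distance of $y^k$, where $k=\kappa(y,v)$. If $k\le\kappa(y,z)$, then $d(z,y)\ge k$, and the first term suffices. If $k=\kappa(y,z)+s$ with $s>0$, then $\ell(y,v)\lesssim(1+s)\,\ell(z,y)$ and $m(v)\gtrsim\nep^{\beta s}m(y\wedge z)$, and the second term suffices.

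By \eqref{flow} and \eqref{V1}, both terms have bounded integrals over $y\in T(v)$. Fubini's theorem ends the proof.
\end{proof}

For $\lambda>0$, the lemma gives $\EE(U_z)\le\int_{B(z,1)}U_z\dm\lesssim\big(m(z)\EE(U_z)\big)^{1/2}$. Hence $\EE(U_z)\lesssim m(z)$, and by \eqref{basic} $U_z\lesssim1$ on $B(z,1)$. We apply the domination principle to the excessive functions $1$ and $g_\lambda(\cdot,y)$, and obtain for all $x,y,z$
\begin{equation}\label{trivial}
g_\lambda(x,z)\lesssim1/m(z)\,,\qquad m(z)\,g_\lambda(x,z)\,g_\lambda(z,y)\lesssim g_\lambda(x,y)\,.
\end{equation}

Next we show that the diffusion is very unlikely to go around a large ball. The Green function with Dirichlet conditions outside an open set $\Omega$ is denoted by $\GG^\Omega_\lambda$.

\begin{lemma}\label{avoid}
Given $K$, let $R$ be sufficiently large and $\Omega=\{d(v,\cdot)>R\}$. If $d(v,x),d(v,y)\ge R+3$ and $(x|y)_v\le K$, then
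$$
\GG^\Omega_\lambda(x,y)\lesssim\big(m(x)m(y)\big)^{-1/2}\exp\big(d(v,x)-c_K\,\nep^{\ep R/2}\big)\,.
$$
\end{lemma}
\begin{proof}
Let $u=\int_{B(y,1)}\GG^\Omega_\lambda(\cdot,y')\dm(y')$ and $\psi=N\theta_v(y,\cdot)$, where $N=\eta\,\nep^{\ep R/2}$. On $\Omega$ we have $|\nabla\psi|^2\le\eta^2W_v$. Moreover, $\psi\le1$ on $B(y,1)$, and by \eqref{bhk} $\psi\ge c_KN-1$ on $B(x,1)$. Since $u\le U_y\lesssim1$, the identity \eqref{agmon} gives
$$
\EE(\nep^\psi u)\le C\,m(y)+\Lambda\eta^2\int\nep^{2\psi}u^2\,W_v\dm\,.
$$
If $\eta$ is a small constant, Lemma \ref{hardy} now shows that the last integral is at most $Cm(y)$. On $B(x,1)$ we have $u\gtrsim m(y)\,\GG^\Omega_\lambda(x,y)$ by Harnack's inequality, and the lemma follows.
\end{proof}

\begin{proposition}\label{ancona}
If $(x|y)_z\le K$, then $g_\lambda(x,y)\sim m(z)\,g_\lambda(x,z)\,g_\lambda(z,y)$, with constants depending on $K$.
\end{proposition}
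\begin{proof}
In view of \eqref{basic} and \eqref{trivial}, we need only the upper bound, and only for $d(x,y)\ge1$. Then $\theta_z(x,y)\ge2c_0$ for some $c_0=c_0(K)>0$.

Fix $z$, and call $D=d(x,z)+d(y,z)$ the size of a pair $(x,y)$. We say that the pair is admissible if
$$
d(x,y)\ge1\qquad{\rm and}\qquad\theta_z(x,y)\ge c_0\,(2-1/D)\,.
$$
Admissible pairs satisfy $(x|y)_z\le K'$, where $K'$ depends on $K$. Let $F(D)$ be the supremum of
$$
\frac{\GG_\lambda(x,y)}{m(z)\,g_\lambda(x,z)\,g_\lambda(z,y)}
$$
over all admissible pairs of size at most $D$. By \eqref{basic} and \eqref{trivial}, $F(D)\lesssim\nep^{CD}$. We must show that $F$ is bounded.

Take an admissible pair of large size $D$, with $r=d(x,z)\ge D/2$, say. Let $v$ be the midpoint of a geodesic from $z$ to $x$. Then $(x|y)_v\le K'$ and $d(v,y)\ge r/2-2K'$, so that Lemma \ref{avoid} applies with $R=r/10$. If $\sigma$ is the exit time from $\Omega$, then
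\begin{equation}\label{markov}
\GG_\lambda(x,y)=\GG_\lambda^\Omega(x,y)+\mathbb E^x\big[\nep^{-\lambda\sigma}\GG_\lambda(Z_\sigma,y)\big]\,.
\end{equation}

Let $d(x',v)=R$. The pair $(x',y)$ has size $D'\le D-2r/5\le4D/5$, and $d(x',y)\ge1$. Joining $x$ to $x'$ through $v$, we see that $\theta_z(x,x')\le r\nep^{-2\ep r/5}\le c_0/(4D)$. Hence $\theta_z(x',y)\ge c_0(2-1/D')$, and $(x',y)$ is admissible.

Since $g_\lambda(\cdot,z)$ is $\lambda$-excessive, the last term of \eqref{markov} is therefore at most $F(4D/5)\,m(z)g_\lambda(x,z)g_\lambda(z,y)$. By Lemma \ref{avoid} and \eqref{basic}, the other term is at most $D^{-1}m(z)g_\lambda(x,z)g_\lambda(z,y)$. We conclude that $F(5D/4)\le F(D)+1/D$ for all large $D$, and so $F$ is bounded.
\end{proof}

Three applications of the proposition show that, if $v$ branches off at $z_j$,
\begin{equation}\label{tripod}
g_\lambda(x,v)\,g_\lambda(v,y)\sim g_\lambda(x,y)\,m(z_j)\,g_\lambda(z_j,v)^2\,.
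\end{equation}

\begin{proposition}\label{g0}
One has $g_0\sim\Gamma$.
\end{proposition}
\begin{proof}
The upper bound follows from Proposition \ref{ancona} with $z=x\wedge y$ and \eqref{trivial}. By \eqref{trivial} again, the lower bound will follow if $g_0(x,z)\gtrsim1/m(z)$ for $z=x^k$. We may assume that $k$ is large.

Put $\chi=\min\big(1,(2-\theta_z(x,\cdot)/\eta)_+\big)$. If $\eta$ is a small constant, \eqref{bhk} shows that $(x|y)_z>\delta$ where $\chi(y)>0$. Since $(x|\xi)_z=0$, this implies $\kappa(z,y)\le\delta$. Where $\chi(y)<1$ we have $(x|y)_z\le C$. For large $k$, moreover, $\chi=1$ on $B(x,4)$.

Let $y$ be within distance $1$ of the set $\{0<\chi<1\}$. Then $y\in T(z)$, and $g_0(x,y)\lesssim g_0(x,z)$ by Proposition \ref{ancona} and \eqref{trivial}. By Caccioppoli's inequality, the mean of $|\nabla U_x|$ over $B(y,1)$ is at most $Cm(x)g_0(x,z)$, for any $\lambda\in(0,1]$. Hence
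$$
\int|\nabla U_x||\nabla\chi|\dm\lesssim m(x)\,g_0(x,z)\int_{T(z)}W_z\dm\lesssim m(x)\,g_0(x,z)\,m(z)\,.
$$
Now let $\psi=\min\big(1,(2-d(z,\cdot)/R)_+\big)$ with $R$ large. By \eqref{flow}, $\int\chi^2|\nabla\psi|^2\dm\lesssim m(z)/R$. Thus
$$
\begin{aligned}
m(x)&=\EE(U_x,\chi\psi)+\lambda\int U_x\,\chi\psi\dm\\
&\lesssim m(x)\,g_0(x,z)\,m(z)+\big(m(x)m(z)/R\big)^{1/2}+\lambda\,\mu(B(z,2R))\,.
\end{aligned}
$$
It remains to let $\lambda\to0$ and then $R\to\infty$.
\end{proof}

From \eqref{tripod} and \eqref{Ej} we now get
\begin{equation}\label{EjGamma}
\int_{E_j(r)}\Gamma(x,v)\,\Gamma(v,y)\dm(v)\gtrsim r\,\Gamma(x,y)\qquad\forall r\ge1\,.
\end{equation}
To study the dependence on $\lambda$, we set
$$
g^{(2)}_\lambda(x,y)=\int g_\lambda(x,v)\,g_\lambda(v,y)\dm(v)=\int_2^\infty(t-2)\,\nep^{-\lambda t}p_t(x,y)\di t\,.
$$
Since $p_t\lesssim p_{t+2}$ for $t\ge1$, one has $g^{(2)}_\lambda\sim-\partial_\lambda g_\lambda$.

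\begin{proposition}\label{resolvent}
For $0<\lambda\le1$,
$$
\nep^{-C\ell\sqrt\lambda}\le\frac{g_\lambda(x,y)}{g_0(x,y)}\le\nep^{-c\,\ell\sqrt\lambda}\qquad{and}\qquad
g^{(2)}_\lambda(x,y)\sim\frac{\ell}{\sqrt\lambda}\,g_\lambda(x,y)\,.
$$
\end{proposition}
\begin{proof}
Put $r=\lambda^{-1/2}$. We apply \eqref{agmon} to $U_z$, with a function $\phi$ which is $0$ on $B(z,r)$ and $1$ outside $B(z,2r)$, and satisfies $|\nabla\phi|\le1/r$. Since $\EE(U_z,\phi^2U_z)=-\lambda\int\phi^2U_z^2\dm$, we get $\int U_z^2\dm\lesssim\int_{B(z,2r)}U_z^2\dm$. As $g_\lambda\lesssim\Gamma$, \eqref{V2} implies that
$$
m(z)\int g_\lambda(z,v)^2\dm(v)\lesssim r\,.
$$
Integrating \eqref{tripod} and summing over $j$, we find $g_\lambda^{(2)}\lesssim\ell\,r\,g_\lambda$. This means that $-\partial_\lambda\log g_\lambda\lesssim\ell/\sqrt\lambda$, and integration in $\lambda$ gives the lower bound for $g_\lambda/g_0$.

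That bound shows that $g_\lambda(z_j,v)\gtrsim1/m(z_j)$ for $v\in E_j(r)$. Integrating \eqref{tripod} over the sets $E_j(r)$, which have bounded overlap, we obtain $g_\lambda^{(2)}\gtrsim\ell\,r\,g_\lambda$. A second integration in $\lambda$ gives the upper bound for $g_\lambda/g_0$.
\end{proof}

\section{Proof of part $(i)$ of Theorem \ref{main}}

Proposition \ref{resolvent} controls averages of $p_t$ in time.

\begin{lemma}\label{tauber}
There is $K_1>1$ such that for all $\tau\ge\ell^2$
$$
\int_\tau^\infty p_t(x,y)\di t\le\frac{C\ell}{\sqrt\tau}\,g_0(x,y)\qquad{and}\qquad
\int_\tau^{K_1\tau}p_t(x,y)\di t\ge\frac{c\,\ell}{\sqrt\tau}\,g_0(x,y)\,.
$$
\end{lemma}
\begin{proof}
Let $\nu$ be the probability measure $g_0^{-1}p_t\di t$ on $[1,\infty)$. By Proposition \ref{resolvent},
$$
\int(1-\nep^{-\lambda t})\di\nu(t)\sim\min(1,\ell\sqrt\lambda)\qquad\forall\lambda\in(0,1]\,.
$$
This gives $\nu([\tau,\infty))\lesssim\ell/\sqrt\tau$ for all $\tau>0$, and hence $\int_1^\tau t\di\nu\lesssim\ell\sqrt\tau$. For $\tau\ge\ell^2$ and $\lambda=1/(N\tau)$ it follows that
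$$
\frac{c\,\ell}{\sqrt{N\tau}}\le\nu([\tau,K_1\tau])+\frac{C\ell}{\sqrt\tau}\Big(\frac1N+\frac1{\sqrt{K_1}}\Big)\,.
$$
We choose first $N$ and then $K_1$ large.
\end{proof}

To remove the averages we use complex times. Fix $y$ and define
$$
\Psi(x)=\liminf_{n\to\infty}\,n^{-1/2}g^{(2)}_{1/n}(x,y)\sim\ell(x,y)\,\Gamma(x,y)\,.
$$
Let $P_t$ be the integral operator with kernel $p_t$. Since $P_tg^{(2)}_\lambda(\cdot,y)\le\nep^{\lambda t}g_\lambda^{(2)}(\cdot,y)$, Fatou's lemma gives $P_t\Psi\le\Psi$. We extend the definition of $\GG_\zeta$ to all $\zeta$ with $\operatorname{Re}\zeta>0$.

\begin{lemma}\label{gain}
There is $c_*>0$ such that for all $\lambda>0$ and all $x$
$$
\lambda\int|\GG_{(1\pm i)\lambda}(x,v)|\,\Psi(v)\dm(v)\le(1-c_*)\,\Psi(x)\,.
$$
\end{lemma}
\begin{proof}
Put $Q(v)=\GG_\lambda(x,v)-|\GG_{(1\pm i)\lambda}(x,v)|\ge0$. Since $P_t\Psi\le\Psi$, it suffices to prove that $\lambda\int Q\,\Psi\dm\gtrsim\Psi(x)$.

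We use the following observation. Let $0<b<1$, and suppose that the measure $p_t(x,v)\di t$ gives mass at least $q$ to each of the intervals $[0,b/(2\lambda)]$ and $[b/\lambda,1/\lambda]$. Then $Q(v)\ge c_b\,q$. Indeed, the integrals of $\nep^{-(1\pm i)\lambda t}p_t$ over the two intervals have modulus at least $cq$, and their arguments differ by an angle between $b/2$ and $1$.

Let $\eta$ be a small constant and $r=\eta/\sqrt\lambda$.

\smallskip
\noindent\emph{Case $r\ge1$.} Let $j\le\min(d,r)$ and $v\in E_j(r)$. By \eqref{branch}, $\ell(x,v)\sim r$ and $\ell(v,y)\gtrsim\max(\ell,r)$. Take $b=1/K_1$. If $\eta$ is small enough, Lemma \ref{tauber} shows that the two intervals have mass at least $g_0(x,v)/2$ and $c\eta\,g_0(x,v)$, respectively. This fixes $\eta$, and gives $Q(v)\gtrsim\Gamma(x,v)$. There are at least $\min(\ell,r)/2$ values of $j$, so \eqref{EjGamma} yields
$$
\lambda\int Q\,\Psi\dm\gtrsim\lambda\,\min(\ell,r)\,\max(\ell,r)\,r\,\Gamma=\eta^2\,\ell\,\Gamma\,.
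$$

\noindent\emph{Case $r<1$.} For $v\in B(x,r)$ and $r^2/8\le t\le r^2$, \eqref{small} gives $p_t(x,v)\gtrsim1/\mu(B(x,r))$. Taking $b=\eta^2/2$, we get $Q(v)\gtrsim r^2/\mu(B(x,r))$. Since $\Psi(v)\sim\Psi(x)$ and $\lambda r^2=\eta^2$, the claim follows.
\end{proof}

\begin{proposition}\label{holo}
There is $\vartheta>0$ such that, for all $x$ and $y$, the function $t\mapsto p_t(x,y)$ extends holomorphically to the sector $|\arg(t-2)|<\vartheta$, where it satisfies
$$
|p_t(x,y)|\lesssim\ell\,\Gamma\,|t-2|^{-3/2}\,.
$$
\end{proposition}
\begin{proof}
Consider the Banach space of Borel functions with norm $\|f\|=\sup|f|/\Psi$. On this space the operators $J(\zeta)=\int_0^\infty\nep^{-\zeta t}P_t\di t$, defined pointwise, satisfy the resolvent identity, and $\|J(\zeta)\|\le1/\operatorname{Re}\zeta$. By Lemma \ref{gain}, $\|J((1\pm i)\lambda)\|\le(1-c_*)/\lambda$. The Neumann series centred at $(1\pm i)\lambda$ therefore converges in the disc of radius $(1+c_*)\lambda$, with norm at most $C/\lambda$. These discs cross the imaginary axis. So $J$ extends holomorphically to a sector $|\arg\zeta|<\pi/2+3\vartheta$, in which $\|J(\zeta)\|\lesssim1/|\zeta|$ and the resolvent identity still holds.

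Let $f=p_2(\cdot,y)$. By Harnack's inequality $f\lesssim g_0(\cdot,y)$, so $\|f\|\lesssim1$. For $\lambda>0$,
$$
J(\lambda)^2f=\int_0^\infty t\,\nep^{-\lambda t}p_{t+2}(\cdot,y)\di t=\nep^{2\lambda}g_\lambda^{(2)}(\cdot,y)\,.
$$
The norm of this function is at most $C\lambda^{-1/2}$, by Proposition \ref{resolvent} if $\lambda\le1$ and trivially if $\lambda>1$. Since $J(\zeta)=\big(I+(|\zeta|-\zeta)J(\zeta)\big)J(|\zeta|)$, we have $|J(\zeta)^2f(x)|\lesssim|\zeta|^{-1/2}\Psi(x)$ in the whole sector. Inverting the Laplace transform along the rays $\arg\zeta=\pm(\pi/2+2\vartheta)$, we get
$$
t\,p_{t+2}(x,y)=\frac1{2\pi i}\int\nep^{t\zeta}\,J(\zeta)^2f(x)\di\zeta\,.
$$
For $|\arg t|<\vartheta$ the right-hand side is holomorphic and bounded by $C|t|^{-1/2}\Psi(x)$.
\end{proof}

We are now ready to prove \eqref{twosided}.

\begin{proof}[Proof of Theorem \ref{main} (i)]
Since $\ell\,\Gamma\,m(x)=\nep^{O(1+d)}$, the estimate follows from \eqref{crude} when $t$ is bounded. For $t\ge3$ we put
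$$
F(s)=F_{t,x,y}(s)=\frac{t^{3/2}\,p_{st}(x,y)}{\ell\,\Gamma}\,.
$$

{\bf Step 1.} We prove the upper bound. We claim that $\int_1^2F\di s\lesssim\nep^{-cd^2/t}$. If $d\ge Nt$, where $N$ is a large constant, this follows from \eqref{crude}. Otherwise, take $\sqrt\lambda=\max(t^{-1/2},\eta d/t)$ with a small constant $\eta\le1/N$. Proposition \ref{resolvent} gives
$$
\int_1^2F\di s\lesssim\frac{\nep^{2\lambda t}\,g_\lambda^{(2)}(x,y)}{\sqrt t\;\ell\,\Gamma}\lesssim\nep^{2\lambda t-c\,d\sqrt\lambda}\lesssim\nep^{-(c\eta-2\eta^2)d^2/t}\,,
$$
which proves the claim. By Proposition \ref{holo}, $F$ is uniformly bounded in $C^2[1,2]$. For such functions, $\|F\|_\infty\lesssim\|F\|_1^{1/2}$ and $\|F'\|_\infty\lesssim\|F\|_\infty^{1/2}$. This gives the upper bound in \eqref{twosided}, and also
\begin{equation}\label{dt}
|\partial_tp_t(x,y)|\lesssim\Gamma\,t^{-2}\,\nep^{-cd^2/t}\qquad\forall t\ge3\,,
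\end{equation}
where a factor $\ell/\sqrt t$ has been absorbed in the exponential.

\smallskip
{\bf Step 2.} We show that for each $N\ge1$
\begin{equation}\label{near}
p_t(x,y)\ge c_N\,\ell\,\Gamma\,t^{-3/2}\qquad{\rm if}~t\ge25~{\rm and}~\ell\le N\sqrt t\,.
\end{equation}
The functions $F$ corresponding to such $t,x,y$ are holomorphic and uniformly bounded in the sector $|\arg(s-1/5)|<\vartheta$. By Lemma \ref{tauber}, their integrals over $[N^2,K_1N^2]$ are at least $c/N$. They thus form a normal family, no limit of which vanishes identically. Each limit has finitely many zeros in $[1/4,3/4]$. By compactness, each $F$ is larger than a positive constant depending on $N$, in all of $[1/4,3/4]$ except a set of measure at most $1/8$.

Let $v\in E_j(\sqrt t)$. Then $\ell(x,v)$ and $\ell(v,y)$ lie between $c\sqrt t$ and $(N+K_0)\sqrt t$. We apply the preceding remark, with $N+K_0$ in place of $N$, to the pairs $(x,v)$ and $(v,y)$, and get
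$$
\int_{1/4}^{3/4}p_{st}(x,v)\,p_{(1-s)t}(v,y)\di s\ge c_N\,t^{-2}\,\Gamma(x,v)\,\Gamma(v,y)\,.
$$
The integral of the left-hand side over all $v\in M$ is $p_t(x,y)/2$. Now \eqref{near} follows from \eqref{EjGamma}, summed over $j$.

\smallskip
{\bf Step 3.} We prove by induction on $k$ that, for a small constant $\eta$ and all $r\ge5$,
\begin{equation}\label{chain}
p_{kr^2}(x,y)\ge\eta^k\,\min(\ell,r)\,r^{-3}\,\Gamma\qquad{\rm if}~d\le kr\,.
\end{equation}
When $d\le(K_0+2)r$, and in particular when $k=1$, this follows from \eqref{near}. Otherwise, consider the points $v\in E_j(r)$ with $(K_0+1)r\le d-j\le(K_0+2)r$. They satisfy $d(x,v)\le(k-1)r$, $\ell(x,v)\gtrsim r$ and $\ell(v,y)\sim r$. By the induction hypothesis and \eqref{near},
$$
p_{(k-1)r^2}(x,v)\,p_{r^2}(v,y)\gtrsim\eta^{k-1}r^{-4}\,\Gamma(x,v)\,\Gamma(v,y)\,.
$$
Integrating by means of \eqref{EjGamma}, we get $p_{kr^2}(x,y)\ge c\,\eta^{k-1}r^{-2}\Gamma$. This proves \eqref{chain} if $\eta\le c$.

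Let now $t\ge25$. The lower bound in \eqref{twosided} follows from \eqref{near} if $d\le\sqrt t$, and from \eqref{crude} if $d\ge t/10$. In the remaining case, take $k=\lceil d^2/t\rceil$ and $r=\sqrt{t/k}$. Then $5\le r\le\ell$, $d\le kr$ and $r^{-2}\ge d\,t^{-3/2}$, so the lower bound follows from \eqref{chain}.
\end{proof}

Combining \eqref{twosided} and \eqref{small}, we obtain for all $t>0$
\begin{equation}\label{alltimes}
p_t(x,y)\asymp\frac{m(x)}{\mu\big(B(x,\min(1,\sqrt t))\big)}\,\frac{\ell\,\Gamma}{(1+t)^{3/2}}\,\nep^{-cd^2/t}\,.
\end{equation}
The factor in front of the exponential changes boundedly when $t$ is doubled.

\section{Proof of parts $(ii)$ and $(iii)$ of Theorem \ref{main}}

We begin with an oscillation estimate in which tents play the role of balls.

\begin{lemma}\label{osc}
There is $\eta>0$ such that, if $d(x,x')\le2$,
$$
|g_0(x,v)-g_0(x',v)|\lesssim\Gamma(x,v)\,\nep^{-\eta\kappa(x,v)}\qquad\forall v\in M\,.
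$$
\end{lemma}
\begin{proof}
Take $\lambda=0$ and $\Omega=T(z^k)$. Since $U_z\sim m(z)\Gamma(z,\cdot)$, we have $U_z\gtrsim1$ on $T(z)$. By \eqref{climb} and \eqref{reverse}, $U_z\lesssim\nep^{-\beta k}$ outside $\Omega$. We fix $k$ so large that the Dirichlet potential of $B(z,1)$ in $\Omega$ satisfies
$$
U_z^\Omega\ge U_z-\sup_{\Omega^c}U_z\gtrsim1\qquad{\rm on}~T(z)\,.
$$
Let $u\ge0$ solve $Lu=0$ in $\Omega$. By Harnack's inequality, $u\gtrsim u(z)\,U_z^\Omega$ on $B(z,1)$, and by the domination principle for the killed diffusion the same is true in $\Omega$. Thus $\inf_{T(z)}u\gtrsim u(z)$. For a bounded solution $u$, we apply this to $\sup u-u$ and $u-\inf u$ and get
\begin{equation}\label{decay}
\operatorname{osc}_{T(z)}u\le(1-c)\operatorname{osc}_{T(z^k)}u\,.
\end{equation}

We may assume that $s=\kappa(x,v)-2a$ is positive. Put $z=x^s$, so that $\kappa(z,v)\ge2a$. Any $w\in T(z)$ then satisfies $d(w,v)\ge a$ and, by \eqref{hyp}, $(w|v)_z\le a+\delta$. Hence $\GG_0(\cdot,v)$ is a solution in $T(z)$. By Proposition \ref{ancona} and \eqref{trivial}, it is bounded there by $C/m(z)\sim\Gamma(x,v)$. Iterating \eqref{decay} along the vertical ray from $x$, we obtain the assertion for $\GG_0$. The last estimate in \eqref{basic} transfers it to $g_0$.
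\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
By the local H\"older estimate, it suffices to show that the oscillation of $(s,x')\mapsto p_s(x',y)$ on $[t-\frac12,t+\frac12]\times B(x,2)$ is at most
$$
C\,\Gamma\,t^{-3/2}\big(1+\ell\,\nep^{-\alpha\kappa(x,y)}\big)\,\nep^{-cd^2/t}\,.
$$
If $t\le5$ or $d\ge t$, the factor $\ell$ can be absorbed in the exponential, and this follows from \eqref{alltimes}. In the remaining case \eqref{dt} takes care of the oscillation in time, and we need only consider a fixed time, which we write as $t+1$. We have
$$
p_{t+1}(x,y)=-\int_1^\infty\partial_sp_{t+s}(x,y)\di s=-\int g_0(x,v)\,\partial_tp_t(v,y)\dm(v)\,,
$$
and the integrals converge absolutely by \eqref{dt}. Lemma \ref{osc} gives
$$
|p_{t+1}(x,y)-p_{t+1}(x',y)|\lesssim t^{-2}\int\Gamma(x,v)\,\Gamma(v,y)\,\nep^{-\eta\kappa(x,v)}\,\nep^{-c\,d(v,y)^2/t}\dm(v)\,.
$$
We split the integral according to the value $j$ of $\lfloor(v|y)_x\rfloor$. By \eqref{hyp}, $\kappa(x,v)\ge\min(j,\kappa(x,y))-\delta$. By \eqref{branch}, the Gaussian factor is at most $C\nep^{-c(d-j)^2/t}\nep^{-d(z_j,v)/\sqrt t}$. Because of \eqref{tripod} and \eqref{V2}, the right-hand side is then dominated by
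$$
\Gamma\,t^{-3/2}\sum_{0\le j\le d}\big(\nep^{-\eta j}+\nep^{-\eta\kappa(x,y)}\big)\,\nep^{-c(d-j)^2/t}
\lesssim\Gamma\,t^{-3/2}\big(\nep^{-cd^2/t}+\ell\,\nep^{-\eta\kappa(x,y)}\big)\,,
$$
where we used $d\lesssim t$. By part (i), the difference is also at most $C\,\Gamma\,t^{-3/2}\ell\,\nep^{-cd^2/t}$. The inequality $\min(p+q,r)\le p+\sqrt{qr}$ combines these two bounds into the required one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iii)]
Here we assume only (H1)--(H3) and \eqref{twosided}. Letting $t\to\infty$ in the inequality $p_t(x,x^s)^2\le p_t(x,x)\,p_t(x^s,x^s)$, we get $m(x^s)\gtrsim(1+s)^2m(x)$ along every vertical ray. By iteration, \eqref{reverse} holds.

For $r\ge1$ we have
\begin{equation}\label{L2}
\int p_{r^2}(x,y)^2\dm(y)=p_{2r^2}(x,x)\sim r^{-3}/m(x)\,.
\end{equation}
For any fixed $a$, one has $p_{r^2}(x,y)\gtrsim r^{-2}/m(x)$ on the part of $T(x)$ where $r\le\ell\le2r$. This part therefore has measure at most $Cr\,m(x)$. The upper bound in \eqref{flow} follows for every $a$, and with it \eqref{V1} and \eqref{V2}.

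Now \eqref{L2} and \eqref{twosided} give $r\lesssim m(x)\int\Gamma^2\nep^{-2d/r}\dm(y)$. By \eqref{reverse}, \eqref{V1} and \eqref{V2}, the points with $\kappa(x,y)\ge N$ or $d\ge Nr$ contribute at most $C(\nep^{-\beta N/2}+\nep^{-N})\,r$ to the right-hand side. Since $\Gamma\lesssim1/m(x)$, we conclude that for a large constant $N$
$$
\mu\{y:\kappa(x,y)<N,~d(x,y)<Nr\}\gtrsim r\,m(x)\,.
$$
This is the lower bound in \eqref{flow}, with $a=N$.
\end{proof}

\section{Proof of Theorem \ref{maximal}}\label{maxsec}

By \eqref{alltimes}, there is $N$ such that $p_t\lesssim p_s$ whenever $Nt\le s\le2Nt$. Hence
$$
\MM f\lesssim\sup_{\tau>0}\frac1\tau\int_0^\tau P_s|f|\di s\,.
$$
The Hopf--Dunford--Schwartz ergodic theorem shows that $\MM$ is of weak type $(1,1)$, and so bounded on $L^2$.

Next we observe that for all $\tau>0$
\begin{gather}
\int\sup_{\tau\le t\le2\tau}p_t(x,y)\,\nep^{d(x,y)/\sqrt\tau}\dm(y)\lesssim1\,,\label{size}\\
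\int\sup_{\tau\le t\le2\tau}|p_t(x,y)-p_t(x',y)|\dm(y)\lesssim\big(d(x,x')/\sqrt\tau\big)^{\alpha}\,.\label{smooth}
\end{gather}
For $\tau\le1$ these follow from the local theory. For $\tau\ge1$, \eqref{size} follows from \eqref{twosided} and \eqref{V1}. If also $d(x,x')\le1$, Theorem \ref{main} (ii) and \eqref{V1} bound the integral in \eqref{smooth} by $Cd(x,x')^\alpha/\sqrt\tau$. Summing along a geodesic, we get the bound $Cd(x,x')/\sqrt\tau$ for $d(x,x')\ge1$. Together with \eqref{size}, this gives \eqref{smooth}.

Write $\MM_\tau f=\sup_{\tau\le t\le2\tau}|P_tf|$. Let $f$ be an atom associated with $R$ and $r$. Then $\|\MM f\|_{L^1(R^*)}\lesssim\mu(R^*)^{1/2}\|f\|_2\lesssim1$. By \eqref{size}, \eqref{smooth} and the cancellation of $f$,
$$
\|\MM_\tau f\|_{L^1(M\setminus R^*)}\lesssim\min\big(\nep^{-r/\sqrt\tau},(r/\sqrt\tau)^\alpha\big)\,.
$$
Summing over $\tau\in2^{\mathbb Z}$, we get $\|\MM f\|_1\lesssim1$. Each function $p_t(x,\cdot)$ is bounded, so $P_t$ can be applied termwise to an atomic decomposition. This proves (i).

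For (ii) we use the test functions of \cite{SV}. In the coordinates $(x_1,x_2,a)$ of $\RR^2\rtimes\RR^+$, let $R_0=[-1,1]^2\times[1/\nep,\nep]$, $R_n=(n,0,1)\cdot R_0$ and $f_n=\chi_{R_n}-\chi_{R_0}$. By \cite[Lemma 4.2]{SV}, $\|f_n\|_{H^1}\gtrsim\log n$. The support of $f_n$ has diameter $O(\log n)$, and its $1$-neighbourhood has bounded measure. Since $|f_n|\le1$, \eqref{size} shows that $\sup_{t\le1}|P_tf_n|$ has bounded integral. For $\tau\ge1$ we have $\|\MM_\tau f_n\|_1\lesssim\min\big(1,(\log n/\sqrt\tau)^\alpha\big)$. Hence $\|\MM f_n\|_1\lesssim\log\log n$ for large $n$, and (ii) follows. \qed

\section{Proof of Theorem \ref{groups}}

A solvable group is called completely solvable if all operators ${\rm ad}\,X$ have real eigenvalues. By a \emph{Heintze group} we mean a simply connected, completely solvable group $N\rtimes\RR$, with $N$ nilpotent and nontrivial, in which the generator of $\RR$ has only positive eigenvalues on the Lie algebra of $N$. Such a group has a left-invariant metric of negative curvature \cite{He}. Conversely, a simply connected, completely solvable group of exponential growth which is Gromov hyperbolic is a Heintze group \cite[Corollary 3]{CT}.

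The following reduction is known; we indicate the argument in order to keep track of the measure.

\begin{lemma}\label{shadow}
Let $G$ be amenable and $K$ a maximal compact subgroup. Then $G/K$ can be identified with a simply connected, completely solvable group $S$, in such a way that the invariant Riemannian metrics of $G/K$ and of $S$ are bi-Lipschitz equivalent and the image of $\rho$ is a right Haar measure of $S$.
\end{lemma}
\begin{proof}
The radical of $G$ is cocompact and acts transitively on $G/K$. Its maximal compact normal subgroup acts trivially. Modulo this subgroup, the radical is the semidirect product of a simply connected normal subgroup $S_1$ and a torus, and $S_1$ acts simply transitively. The real shadow construction \cite{CKLNO} provides a torus $\mathbb T$ and a simply connected, completely solvable group $S$ with $S_1\rtimes\mathbb T=S\rtimes\mathbb T$.

We thus pass from $G$ to $S$ through a chain of groups acting properly and transitively on $G/K$. Of two consecutive groups, regarded as transformation groups, one is closed and normal in the other. So they have a common invariant Riemannian metric, and their modular functions agree on the smaller group. The images of their right Haar measures are then relatively invariant with the same character, and hence proportional.
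\end{proof}

The projection $\pi:G\to S$ is a quasi-isometry, and the measure of $B(x,1)$ is comparable to that of $B(\pi x,1)$.

\begin{proof}[Proof of the sufficiency]
Groups of polynomial growth are covered by the two-sided Gaussian bounds of \cite{SS}. Any other connected Lie group has exponential growth. If it is amenable and hyperbolic, the group $S$ of Lemma \ref{shadow} is a Heintze group $N\rtimes\RR$. We give $S$ a left-invariant metric of curvature at most $-1$, so that (H1)--(H3) hold.

Let $X$ be the unit vector orthogonal to the Lie algebra of $N$ whose eigenvalues there are positive. In the coordinates $n\exp(sX)$, the right Haar measure is $\di n\di s$. The curves $s\mapsto n\exp(sX)$ are geodesics, which approach each other as $s\to+\infty$. For their common endpoint $\xi$ we have $h=s$. The tent $T(e)$ contains $V_1\times(-\infty,0]$ and is contained in $V_2\times(-\infty,a]$, for some bounded neighbourhoods $V_1,V_2$ of the identity in $N$. On these sets, the distance to $e$ is $|s|+O(1)$. This proves \eqref{flow} at $e$. Left translations preserve $\kappa$ and multiply the measure by constants, so \eqref{flow} holds everywhere.

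The group $G$ satisfies (H1) by left invariance. As observed in Section \ref{geom}, (H2), (H3) and \eqref{flow} pass from $S$ to $G$. Thus $p^A_t$ and $p^I_t$ both satisfy \eqref{alltimes}, and \eqref{aronson} follows.
\end{proof}

For the necessity we need three more lemmas. The Aronson property makes sense on any weighted Riemannian manifold. Since \eqref{aronson} is an equivalence relation between kernels, the property is not affected by a bi-Lipschitz change of the metric.

\begin{lemma}\label{descent}
The Aronson property passes from $G$ to $G/H$ if $H$ is a closed normal subgroup and $G/H$ has its right Haar measure, or if $H$ is compact and $G/H$ carries the image of $\rho$.
\end{lemma}
\begin{proof}
We choose the metrics so that $\pi:G\to G/H$ is a Riemannian submersion. Then the horizontal lift of a vector field $Y$ has divergence $({\rm div}\,Y)\circ\pi$ with respect to the given measures. For normal $H$ this holds because left-invariant fields are divergence free. For compact $H$ it holds because the lift is right $H$-invariant.

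Given a coefficient matrix $\bar A$ on $G/H$, let $A$ be its lift on horizontal vectors and the identity on vertical ones. Let $0\le f\le1$. Then $u=(\nep^{-tL_{\bar A}}f)\circ\pi$ is a local weak solution of the heat equation for $L_A$. The semigroup gives the minimal nonnegative solutions and is conservative. Applying this to $u$ and $1-u$, we get $u=\nep^{-tL_A}(f\circ\pi)$. So the transition probabilities on $G/H$ are the images of those on $G$, and \eqref{aronson} descends.
\end{proof}

\begin{lemma}\label{polydecay}
If $G$ is noncompact and has the Aronson property, then $p_t^I(e,e)\gtrsim t^{-N}$ for some $N$ and all $t\ge1$.
\end{lemma}
\begin{proof}
Choose $A$ equal to $I$ on one sequence of balls and to $2I$ on another, the radii tending to infinity. The Dirichlet heat kernels of these balls are majorized by $p_t^A$. We translate their centres to $e$ and pass to the limit in \eqref{aronson}, getting $p^I_t\le c_3p^I_{c_4t}$ and $p^I_{2t}\le c_3p^I_{c_4t}$. The second inequality forces $c_4\ge2$, by Varadhan's formula $\lim_{t\to0}4t\log p^I_t=-d^2$. Since $p^I_t(e,e)$ is decreasing, the first one then gives $p^I_t(e,e)\le c_3p^I_{2t}(e,e)$.
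\end{proof}

Let ${\rm Aff}$ be the two-dimensional $ax+b$ group. For $q>0$, let ${\rm Sol}_q$ be the group $\RR^2\rtimes\RR$ with left-invariant fields $\partial_s$, $\nep^s\partial_{b_1}$, $\nep^{-qs}\partial_{b_2}$. The first example below exploits the fact, familiar from \cite{Va}, that the decay of heat kernels on solvable groups is governed by the opening of a cone.

\begin{lemma}\label{bad}
The groups ${\rm Aff}\times\RR$ and ${\rm Sol}_q$ do not have the Aronson property.
\end{lemma}
\begin{proof}
On ${\rm Aff}\times\RR$ we use the fields $\partial_s$, $\nep^s\partial_b$, $\partial_w$ and the measure $\di b\di s\di w$. Theorem \ref{main} applied to the first factor shows that $p_t^I(e,e)\sim t^{-2}$ for $t\ge1$. The change of variables
$$
s=\max(v_1,v_2)\,,\qquad w=v_1-v_2
$$
is bi-Lipschitz and preserves Lebesgue measure, and $\nep^{2s}\sim\nep^{2v_1}+\nep^{2v_2}$. So there is a coefficient matrix $A$ such that
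$$
L_A=\big(-\partial_{v_1}^2-\nep^{2v_1}\partial_b^2\big)+\big(-\partial_{v_2}^2-\nep^{2v_2}\partial_b^2\big)\,.
$$
A Fourier transformation in $b$ separates the variables. By Plancherel's theorem, $p_t^A(e,e)=\int q_t(b)^2\di b$, where $q_t(b)$ is the heat kernel of ${\rm Aff}$ between $(0,0)$ and $(b,0)$. By \eqref{twosided},
$$
q_t(b)\lesssim t^{-3/2}\,\frac{\log(2+|b|)}{1+|b|}\,.
$$
Thus $p_t^A(e,e)\lesssim t^{-3}$, and \eqref{aronson} fails.

On ${\rm Sol}_q$ the heat kernel decays faster than any power \cite{Va}, which contradicts Lemma \ref{polydecay}. Here is a direct argument. One has $p^I_t(e,e)=(2\pi)^{-2}\int k_t(\omega)\di\omega$, where $k_t(\omega)$ is the value at $(0,0)$ of the heat kernel of $-\partial_s^2+\omega_1^2\nep^{2s}+\omega_2^2\nep^{-2qs}$. If $|\omega_1|,|\omega_2|\ge t^{-N}$, the potential exceeds $1$ outside an interval of length $O(\log t)$. Then $k_t(\omega)\le\nep^{-c_Nt/\log^2t}\,k_1(\omega)$ for large $t$. The other $\omega$ contribute $O(t^{-N})$, because $k_t(\omega)$ decreases in $t$, $|\omega_1|$ and $|\omega_2|$, and $k_1$ is integrable on each coordinate axis.
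\end{proof}

\begin{proof}[Proof of the necessity]
Suppose that $G$ has the Aronson property and is not of polynomial growth. On a nonamenable group $L_I$ has a spectral gap, so $G$ is amenable by Lemma \ref{polydecay}. The group $S$ of Lemma \ref{shadow} is not nilpotent. By Lemmas \ref{descent} and \ref{bad}, neither ${\rm Aff}\times\RR$ nor any ${\rm Sol}_q$ is a quotient of $S$.

Let $\mathfrak s$ be the Lie algebra of $S$, $\mathfrak n=[\mathfrak s,\mathfrak s]$ and $k=\dim\mathfrak s/\mathfrak n$. The abelian algebra $\mathfrak s/\mathfrak n$ acts with real weights on $V=\mathfrak n/[\mathfrak n,\mathfrak n]$, and each weight occurs in a one-dimensional quotient of $V$. The weights of $\mathfrak s$ on $\mathfrak n$ are sums of weights on $V$. Since $\mathfrak s$ is not nilpotent, some weight on $V$ is nonzero. Hence $\mathfrak s$ has a quotient of dimension $k+1$ whose derived algebra is one-dimensional and not central. That quotient is the Lie algebra of ${\rm Aff}\times\RR^{k-1}$, and so $k=1$.

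We may thus write $\mathfrak s=\mathfrak n\rtimes\RR X$. Since $\mathfrak n=[X,\mathfrak n]+[\mathfrak n,\mathfrak n]$, the operator ${\rm ad}\,X$ is invertible on $V$. If it had eigenvalues of both signs, some ${\rm Sol}_q$ would be a quotient of $S$. So all its eigenvalues on $V$, and therefore on $\mathfrak n$, have the same sign, and $S$ is a Heintze group. Being quasi-isometric to $S$, the group $G$ is Gromov hyperbolic. This ends the proof of Theorem \ref{groups}.
\end{proof}

\end{document}
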